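# Well-posedness and geometric uniqueness for the vacuum Einstein equations with covariant data on an arbitrary timelike boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vacuum Einstein equations in a region with a timelike boundary. On the boundary we prescribe one symmetric tensor, built locally from the induced metric and the second fundamental form. The main result is local existence, continuous dependence and uniqueness up to isometry for smooth data. After a suitable choice of two constants it applies to every compact timelike boundary, without any convexity assumption. For the proof, we turn the linearized boundary condition into wave equations for auxiliary variables on the boundary. The normal components of the metric then satisfy a Maxwell system that violates the uniform Kreiss condition. We construct a symmetrizer that couples this system to the displacement of the boundary.

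## 1 Introduction

Numerical simulations and quasi-local descriptions of gravitational fields are set in regions of finite spatial extent. For the Cauchy problem, geometric data determine the spacetime up to isometry. In the presence of a timelike boundary one asks for data with the same properties: they should be freely prescribable, be computable from the geometry of the boundary, and determine the solution up to isometry. This is Friedrich's problem of *geometric uniqueness* [10]; see also [20].

The first well-posed initial boundary value problem was found by Friedrich and Nagy [11]. A formulation in harmonic gauge is due to Kreiss, Reula, Sarbach and Winicour [14]. In both, the boundary data depend on gauge choices. An and Anderson [1] obtained geometric uniqueness with data that refer to an auxiliary wave map, and hence depend nonlocally on the metric.

Local covariant conditions have so far been treated only for special boundaries. Fournodavlos and Smulevici [8, 9] solved the totally geodesic and umbilic cases, in which there is no free boundary function. Prescribing the induced metric is ill-posed in general [2]. An and Anderson [3] proved that it is well-posed when the Brown–York tensor is Lorentzian, a convexity assumption that excludes a hyperplane in Minkowski space. This is the closest earlier result. Their twisted Dirichlet data [3] involve the bulk volume form, and are not invariant under all diffeomorphisms fixing the boundary. Prescribing the conformal class and the mean curvature, as proposed in [2], gives an ill-posed linearized problem in a spherical cavity [4, 16]. See [22] for a recent analysis of boundary stability.

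A similar structure appears in the work of Liu, Schlottbom, van der Vegt and Xu [15] on the Maxwell equations. There the boundary condition is an evolution system for auxiliary boundary variables, completed by an extra equation for a degenerate component. The uniform Kreiss condition fails, and stability is recovered with symmetrizers adapted to that failure. Our analysis of the Einstein equations has analogous features, with a differential symmetrizer in place of pseudo-differential ones.

In this paper we prescribe the tensor (2.1) below. To our knowledge, it gives the first family of local covariant boundary conditions that is shown to be well-posed near every vacuum solution with a compact timelike boundary.

Several ingredients come from earlier work. The combination of intrinsic and extrinsic curvature in (2.1) occurs in the brane model of Dvali, Gabadadze and Porrati [7], and the conformal shift in our variable $\tau$ follows [17]. We use the Bianchi identity as DeTurck [6] did for prescribed Ricci curvature. From [3] we take the Gauss equation as an equation for the boundary displacement, and the use of the Nash–Moser theorem on the space of vacuum solutions. The main new step is the cancellation between the two fluxes computed in Section 5.

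Section 2 states the problem and the main result. Section 3 derives the auxiliary boundary system, and Section 4 examines the Kreiss condition. The symmetrizer is constructed in Section 5. Sections 6 and 7 solve the linearized and nonlinear problems. The appendices contain energy inequalities and the inverse function theorem.

## 2 Einstein equations with covariant boundary data

Let $n\ge3$, and let $\Sigma$ be a compact $n$-manifold with boundary $S$. Set
$$M_T=[0,T]\times\Sigma,\quad \Gamma_T=[0,T]\times S,\quad \Sigma_t=\{t\}\times\Sigma,\quad S_t=\{t\}\times S .$$
We often omit $T$. All fields are smooth up to the boundary. A field is *$t$-flat* if it vanishes to infinite order at $t=0$.

A Lorentzian metric $g$ on $M$ is *admissible* if every $\Sigma_t$ is spacelike and $\Gamma$ is timelike. We write $\nu$ for the outward unit normal of $\Gamma$, $\top$ for tangential parts, and
$$\gamma=g^\top,\qquad K=(\nabla\nu)^\top,\qquad H=\operatorname{tr}_\gamma K .$$
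The future unit normal of $S_t$ in $(\Gamma,\gamma)$ is denoted by $e$. For constants $m,\lambda$ define
$$h(g)=\operatorname{Ric}(\gamma)+m\Big(K+\frac{H}{n-2}\,\gamma\Big)+\lambda\gamma. \tag{2.1}$$
This operator is local, and $h(\Psi^*g)=(\Psi|_\Gamma)^*h(g)$ for every diffeomorphism $\Psi$ preserving $\Gamma$. Given $\Lambda\in\mathbb R$ and a symmetric tensor $h_*$ on $\Gamma$, we consider
$$\mathcal E(g):=\operatorname{Ric}(g)-\Lambda g=0\ \text{ in }M,\qquad h(g)=h_*\ \text{ on }\Gamma. \tag{2.2}$$

We also prescribe the *Cauchy data*, which are the two fundamental forms of $\Sigma_0$, and the *corner datum*, which is the value of $g$ on $TM|_{S_0}$. Given the Cauchy data, the latter amounts to the initial value of $\gamma$ and the angle between $\Sigma_0$ and $\Gamma$.

The data are *compatible* if some admissible $g_0$ has these Cauchy and corner data, and $\mathcal E(g_0)$ and $h(g_0)-h_*$ are $t$-flat. This condition is necessary for a smooth solution. It restricts only the Taylor series of $h_*$ at $S_0$.

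Let $\beta=\operatorname{div}-\frac12d\operatorname{tr}$, and let $\delta^*$ be the symmetrized covariant derivative. The operators $\beta,\delta^*,\operatorname{div},\operatorname{tr},\Box$ refer to $\gamma$ unless they carry the subscript $g$. Define
$$G(\gamma,K,h)=H^2-K_{ab}K^{ab}+\tfrac{2(n-1)}{n-2}\,mH+n\lambda+(n-1)\Lambda-\operatorname{tr}h,$$
$$\Pi=\Big(H+\frac{n-1}{n-2}\,m\Big)\gamma-K,\qquad\text{so that}\quad \frac{\partial G}{\partial K_{ab}}=2\Pi^{ab}. \tag{2.3}$$

**Lemma 2.1.** *Every admissible metric satisfies*
$$\beta\,h(g)=m\,\mathcal E(\nu,\cdot)^\top,\qquad G(\gamma,K,h(g))=\mathcal E(\nu,\nu)-\operatorname{tr}\mathcal E^\top. \tag{2.4}$$

*Proof.* We have $\beta\operatorname{Ric}(\gamma)=\beta\gamma=0$ and $\beta\big(K+\frac{H}{n-2}\gamma\big)=\operatorname{div}K-dH$. The first identity is therefore the Codazzi equation. The second follows from the trace of (2.1) and the Gauss equation
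$$\operatorname{tr}\operatorname{Ric}(\gamma)=(n-1)\Lambda+\operatorname{tr}\mathcal E^\top-\mathcal E(\nu,\nu)+H^2-K_{ab}K^{ab}.\qquad\square$$

### 2.1 Main results of the well-posedness analysis

**Assumption 2.2.** (i) The tensor $h(g)$ is nondegenerate. (ii) We have $\Pi(e,e)<0$, and $\Pi$ is positive definite on $TS_t$.

**Theorem 2.3 (Well-posedness).** *Let the data be compatible, and let $g_0$ satisfy Assumption 2.2 on $S_0$.*

*(a) For some $T>0$, problem (2.2) has an admissible solution $g$ on $M_T$ such that $g-g_0$ is $t$-flat.*

*(b) If $\tilde g$ is another admissible solution with the same Cauchy, corner and boundary data, then $\tilde g=\Psi^*g$ near $\Sigma_0$. Here $\Psi$ is a diffeomorphism between neighborhoods of $\Sigma_0$ that fixes $\Sigma_0$ and $\Gamma$ pointwise.*

*(c) If such pairs $(g_0,h_*)$ depend continuously in $C^\infty$ on a parameter in a compact metric space, then $T$ can be chosen independent of the parameter, and $g$ continuous in it.*

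*(d) Suppose that $g_0$ solves $\mathcal E(g_0)=0$ on a given $M_T$ and satisfies Assumption 2.2 on $\Gamma_T$. For all $t$-flat $k$ in a $C^\infty$ neighborhood of zero, there is a solution on all of $M_T$ with $h_*=h(g_0)+k$ and $g-g_0$ $t$-flat. It is a smooth tame function of $k$.*

**Remark 2.4.** Assumption 2.2 places no restriction on the geometry. For $m=\ell^{-1}$ and $\lambda=\ell^{-2}$,
$$\ell^2h(g)=\gamma+\ell\Big(K+\frac{H}{n-2}\gamma\Big)+\ell^2\operatorname{Ric}(\gamma),\qquad \ell\,\Pi=\frac{n-1}{n-2}\gamma+\ell(H\gamma-K).$$
By compactness, **every admissible metric satisfies Assumption 2.2 on $\Gamma_T$ for all sufficiently small $\ell>0$**. Our condition is thus a singular perturbation of the Dirichlet condition. The theorem concerns smooth solutions on finite time intervals; we make no claim about optimal regularity or long-time behavior.

## 3 Linearized equations with auxiliary boundary variables

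### 3.1 Definitions and norms

Primes denote linearizations. The symbol $O(\cdots)$ denotes an expression linear in its arguments, with coefficients depending smoothly on the point and on a finite jet of $g$. The derivative $\nabla$ includes the normal direction for fields on $M$, and is intrinsic for fields on $\Gamma$. Norms $|\cdot|$ refer to a fixed Riemannian metric, and $\langle\cdot,\cdot\rangle$ refers to $\gamma$.

We extend $e$ to a future unit timelike field on $M$. We extend $\nu$ to a field that, near $\Gamma$, has unit length and is orthogonal to $e$. Put $L=e+\nu$ and $\underline L=e-\nu$, and let $e_B$ be a local orthonormal frame of $TS_t$.

A map is *causal* if inputs that agree for $t\le t_1$ have outputs that agree for $t\le t_1$. Linear maps $V(g)$ satisfy *tame estimates* if, for a fixed $r$, all $N$, and all relevant $g$ in a $C^r$ neighborhood of any given metric,
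$$\|V(g)k\|_{C^N}\le C_N\big(\|k\|_{C^{N+r}}+\|g\|_{C^{N+r}}\|k\|_{C^r}\big).$$
In all linear problems, the unknowns and the sources are $t$-flat.

**Definition 3.1.** A system for a field $u$ on $M$ and a field $z$ on $\Gamma$ is *triangular* if $u$ splits near $\Gamma$ into components $u_0,\dots,u_I$ such that
$$\begin{aligned}
\Box_gu&=O(\nabla u,u)+s_1&&\text{in }M,\\
u_0&=O(z)+s_2&&\text{on }\Gamma,\\
\nabla_Lu_i&=O(\nabla u_0,\dots,\nabla u_{i-1},u,\nabla z,z)+s_{3,i}&&\text{on }\Gamma,\quad i\ge1,\\
\mathsf Pz&=O(\nabla u,u,\nabla z,z)+s_4&&\text{on }\Gamma .
\end{aligned}$$
Here $\mathsf P$ is block diagonal. Its blocks are $\Box$ or, under Assumption 2.2(ii), $\Pi^{ab}\nabla_a\nabla_b$. The unknowns $u_0$ and $z$ may be absent.

This extends the hierarchical Sommerfeld conditions of [14]. For a list $Y$ of first derivatives of $u$, define
$$\begin{aligned}
\mathcal N(t)&=\int_{\Sigma_t}|\nabla u|^2+\int_{S_t}|\nabla z|^2+\int_{\Gamma_t}|Y|^2,\\
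\mathcal D(t)&=\|s_1\|^2_{L^2(M_t)}+\|s_2\|^2_{H^1(\Gamma_t)}+\|s_3\|^2_{L^2(\Gamma_t)}+\|s_4\|^2_{L^2(\Gamma_t)} .
\end{aligned}\tag{3.1}$$
The *strong estimate* is $\mathcal N\le C\mathcal D$ with $Y=\nabla u$. The following lemma is proved in Appendix A.

**Lemma 3.2.** *A triangular system satisfies the strong estimate and has a unique solution for all sources. Its solution operator is causal and satisfies tame estimates.*

### 3.2 The auxiliary boundary system

Until the end of Section 6, $g$ is admissible, solves $\mathcal E(g)=0$, and satisfies Assumption 2.2 on $\Gamma$. We write $h=h(g)$. The linearized problem is
$$\mathcal E'(\dot g)=0,\qquad h'(\dot g)=k. \tag{3.2}$$
For both $g$ and $\gamma$ we use the standard formulas
$$\operatorname{Ric}'(\theta)=-\tfrac12\Box\theta+\delta^*\beta\theta+O(\theta),\qquad 2\beta\delta^*\omega=\Box\omega+\operatorname{Ric}\,\omega. \tag{3.3}$$
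In coordinates on $\Gamma$,
$$(\beta h)_c=\gamma^{ab}\big(\partial_ah_{bc}-\tfrac12\partial_ch_{ab}-\Gamma^d_{ab}h_{dc}\big). \tag{3.4}$$
Varying $\gamma$ in the direction $\theta$ with $h$ fixed therefore gives
$$\beta'(\theta)h=-h\,\beta\theta+O(\theta), \tag{3.5}$$
where $h$ acts as an endomorphism.

We seek a solution in the form
$$\dot g=u+\mathcal L_\xi g,\qquad \xi|_\Gamma=X+f\nu,$$
with $X$ tangent to $\Gamma$. Thus $f$ is the normal displacement of the boundary. Put $\bar u=u-\frac12(\operatorname{tr}_gu)g$ and $P=1-\nu\otimes\nu^\flat$. On $M$ define
$$U=u(P\cdot,P\cdot),\quad A=\bar u(\nu,\cdot),\quad F=dA,\quad \kappa=\operatorname{div}_gA,\quad Z=\beta_gu .$$
Near $\Gamma$, the pair $(U,A)$ determines $u$. On $\Gamma$ define
$$v=A^\top,\quad w=v+df,\quad \tau=u^\top+2f\Big(K+\frac{m}{n-2}\gamma\Big),\quad D=\beta\tau-mv .$$
The variations of $\gamma$ and $K$ in the direction $\dot g$ do not depend on how $\xi$ is extended to $M$. With $\theta_0=u^\top+2fK$, they are
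$$\theta=\theta_0+\mathcal L_X\gamma,\qquad \dot K=\tfrac12(\nabla_\nu u)^\top-\delta^*w+\mathcal L_XK+O(u,f). \tag{3.6}$$

The *auxiliary system* for $(u,X,f)$ consists of
$$\mathcal E'(u)-\delta_g^*Z=0\quad\text{in }M \tag{3.7a}$$
and the following equations on $\Gamma$:
$$h'(\dot g)-\delta^*D=k, \tag{3.7b}$$
$$\beta k+\beta'(\theta)h+hD=0, \tag{3.7c}$$
$$G'(\theta,\dot K,k)=0, \tag{3.7d}$$
$$Z^\top+Z(\nu)e^\flat=D, \tag{3.7e}$$
$$A(L)=0. \tag{3.7f}$$

**Lemma 3.3 (Normal form).** *With $b=(\tau,X)$ as an independent unknown, system (3.7) takes the form*
$$\Box_gu=O(u)+s_1, \tag{3.8a}$$
$$(u^\top,A(L))=O(b,f)+s_2, \tag{3.8b}$$
$$F(\nu,\cdot)^\top+\kappa e^\flat+2\Pi\,df-\tfrac12d\operatorname{tr}\tau=O(u,f)+s_3, \tag{3.8c}$$
$$\Pi^{ab}\nabla_aw_b=O(\nabla U,u,\nabla b,b,f)+s_{4,1}, \tag{3.8d}$$
$$\Box b=O(\nabla U,\operatorname{div}v,u,\nabla b,b,df,f)+s_{4,2}, \tag{3.8e}$$
*where $s_1=s_2=s_3=0$ and $s_4=O(k,\nabla k)$.*

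*Proof.* Equation (3.8a) follows from (3.3). Equation (3.8b) consists of the definition of $\tau$ and (3.7f). By (2.3) and (3.6), equation (3.7d) is (3.8d).

Since $\beta(f\gamma)=-\frac{n-2}{2}df$, we have
$$D=\beta\theta_0-mw. \tag{3.9}$$
By covariance, $X$ contributes $\mathcal L_Xh$ to $h'(\dot g)$. Hence (3.3) and (3.6) give
$$\begin{aligned}
h'(\dot g)&=-\tfrac12\Box\theta_0+\delta^*(\beta\theta_0-mw)-\tfrac{m}{n-2}(\operatorname{div}w)\gamma+O(\nabla U,u,f,\nabla X,X)\\
&=-\tfrac12\Box\tau+\delta^*D-\tfrac{m}{n-2}(\operatorname{div}v)\gamma+O(\nabla U,u,f,\nabla X,X).
\end{aligned}$$
Thus (3.7b) is the equation for $\tau$ in (3.8e). Next, $D-\beta\theta=-mw-\Box X^\flat+O(X)$. By (3.5) and the invertibility of $h$, equation (3.7c) is the equation for $X$ in (3.8e).

Finally, $Z=\operatorname{div}_g\bar u$ and $\bar u^\top=u^\top-(A(\nu)+\operatorname{tr}u^\top)\gamma$. Therefore
$$Z(\nu)=\kappa+O(u),\qquad Z^\top=F(\nu,\cdot)^\top+\operatorname{div}u^\top-d\operatorname{tr}u^\top+O(u).$$
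The definition of $\tau$ yields
$$\operatorname{div}u^\top-d\operatorname{tr}u^\top=\beta\tau-\tfrac12d\operatorname{tr}\tau+2\Pi\,df+O(f).$$
The term $\beta\tau$ cancels in (3.7e), which becomes (3.8c). $\square$

The same tensor $\Pi$ occurs in (3.8c) and (3.8d). The stability proof rests on this fact.

### 3.3 Recovery of the linearized Einstein equations

**Lemma 3.4.** *(a) If $(u,X,f)$ solves (3.7), then $\dot g$ solves (3.2).*

*(b) Every solution of (3.2) can be written as $u+\mathcal L_\xi g$, where $(u,X,f)$ solves (3.7).*

*Proof.* (a) We have $\mathcal E'(\dot g)=\mathcal E'(u)=\delta_g^*Z$. The linearized Bianchi identity gives $\Box_gZ+\Lambda Z=0$. Linearizing the first identity in (2.4) and inserting (3.7b) and (3.7c), we find
$$\beta\delta^*D-hD=m\,(\delta_g^*Z)(\nu,\cdot)^\top .$$
Thus $\Box D=O(\nabla Z,D)$. Linearizing the second identity and subtracting (3.7d) gives
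$$-\operatorname{div}D=(\nabla_\nu Z)(\nu)-\operatorname{div}Z^\top+O(Z).$$
By (3.7e), this reads $L(Z(\nu))=O(Z)$. Together with the Dirichlet condition (3.7e), these equations form a homogeneous triangular system for $(Z,D)$. Hence $Z=0$ and $D=0$, and (3.2) follows.

(b) We choose $\xi$ so that $u=\dot g-\mathcal L_\xi g$ satisfies $Z=0$, $A(L)=0$ and $D=0$. On $\Gamma$,
$$\begin{aligned}
\overline{\mathcal L_\xi g}(\nu,L)&=g(\nabla_L\xi,\nu)+g(\nabla_\nu\xi,e)-\operatorname{div}X+O(\xi),\\
w&=\dot g(\nu,\cdot)^\top-(\nabla_\nu\xi^\flat)^\top+O(\xi).
\end{aligned}$$
We also have (3.9), with $\theta_0=\dot g^\top-\mathcal L_X\gamma$. Up to sources determined by $\dot g$, the requirements are therefore
$$\Box_g\xi=O(\xi),\quad \xi^\top=X,\quad L(g(\xi,\nu))=O(\nabla(P\xi),\xi),\quad \Box X=O(\nabla\xi,\xi).$$
This system is triangular, so it is solvable. Equations (3.7a), (3.7b), (3.7e) and (3.7f) then hold by construction. Equations (3.7c) and (3.7d) follow by linearizing (2.4). $\square$

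## 4 Failure of the uniform Kreiss condition

Put $\Theta=F(e,\cdot)^\top$. Then $\Theta=\iota_e\,dv=\iota_e\,dw$. Since $\Theta(e)=0$, the quantity $\langle\Theta,\Theta\rangle$ is comparable to $|\Theta|^2$. For $0\le\varepsilon\le1$, let $(3.8)_\varepsilon$ denote system (3.8) with arbitrary sources and with $\varepsilon\Theta$ added to the left side of (3.8c).

Consider the Minkowski half-space $x^1<0$ and the mode
$$A=\exp(st+\mu x^1+i\omega x^2)\,dx^3,\qquad \mu=\sqrt{s^2+\omega^2},\qquad (U,b,f)=0 .$$
It satisfies the principal parts of all equations except (3.8c), where it produces the factor $\mu+\varepsilon s$. For $\varepsilon=0$ this factor vanishes at $s=\pm i\omega$. The uniform Kreiss condition thus fails at glancing frequencies, and we shall estimate only some of the boundary derivatives of $u$. The other end of the family is simpler.

**Lemma 4.1.** *System $(3.8)_1$ is triangular, with $z=(b,f)$.*

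*Proof.* Take $u_0=(U,A(L))$, $u_1=(A(e_B))_B$ and $u_2=A(\underline L)$. The derivatives of $u$ in the $e_B$ and $e$ components of (3.8c) are
$$F(L,e_B)=(\nabla_LA)(e_B)-(\nabla_{e_B}A)(L),$$
$$F(\nu,e)-\kappa=(\nabla_LA)(\underline L)-\sum_B(\nabla_{e_B}A)(e_B).$$
These have the required form, as do the other equations. $\square$

## 5 Symmetrizer for the Maxwell block

### 5.1 Interior part

The pair $(F,\kappa)$ satisfies
$$dF=0,\qquad \nabla^\mu F_{\mu\alpha}+\nabla_\alpha\kappa=J_\alpha,\qquad J=\Box_gA-\Lambda A .$$
These are the Maxwell equations with an additional scalar, as in hyperbolic divergence cleaning [18]. Define
$$Q_{\mu\rho}=F_{\mu\alpha}F_\rho{}^\alpha-\tfrac14g_{\mu\rho}F_{\alpha\beta}F^{\alpha\beta}+\kappa F_{\rho\mu}-\tfrac12\kappa^2g_{\mu\rho}.$$

**Lemma 5.1.** *Write $F(\nu,\cdot)^\top=j-\varepsilon\Theta-\kappa e^\flat$ on $\Gamma$. There are $c,C>0$ such that*
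$$\begin{aligned}
c\int_{\Sigma_t}(|F|^2+\kappa^2)&+\int_{\Gamma_t}\big(\kappa^2+\varepsilon\langle\Theta,\Theta\rangle\big)\\
&\le\int_{\Gamma_t}\big(\langle j,\Theta\rangle-\kappa j(e)\big)+C\int_{M_t}(|J|^2+|F|^2+\kappa^2).
\end{aligned}$$

*Proof.* The equations give $\nabla^\mu Q_{\mu\rho}=F_\rho{}^\alpha J_\alpha-\kappa J_\rho$. We apply the divergence theorem to $Q(\cdot,e)$.

Choose an orthonormal frame $E_0,\dots,E_n$ such that $E_0$ is the future normal of $\Sigma_t$ and $e=\cosh\vartheta\,E_0+\sinh\vartheta\,E_1$. With $R=\sum_{\mu<\alpha}F_{\mu\alpha}^2+\kappa^2$,
$$Q(E_0,e)=\tfrac12R\cosh\vartheta+\Big(\sum_{i\ge2}F_{0i}F_{1i}+\kappa F_{10}\Big)\sinh\vartheta\ \ge\ \tfrac12R\exp(-|\vartheta|).$$
On $\Gamma$ we have $F(\nu,e)=j(e)+\kappa$, so
$$Q(\nu,e)=\langle j,\Theta\rangle-\varepsilon\langle\Theta,\Theta\rangle-\kappa j(e)-\kappa^2.\qquad\square$$

### 5.2 Boundary part

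The leading part of the current $j$ will be $-2\Pi w$, as in London's law for a superconducting sheet. The corresponding energy has the opposite flux.

**Lemma 5.2.** *There are $c,C>0$ such that every $t$-flat one-form $w$ on $\Gamma$ satisfies*
$$c\int_{S_t}|w|^2\le\int_{\Gamma_t}\Big(2\langle\Pi w,\iota_e\,dw\rangle-2w(e)\,\Pi^{ab}\nabla_aw_b+C|w|^2\Big).$$

*Proof.* Let $I=2w(e)(\Pi w)^\sharp-\Pi(w,w)e$. Up to terms quadratic in $w$,
$$\operatorname{div}I=2w(e)\,\Pi^{ab}\nabla_aw_b-2\langle\Pi w,\iota_e\,dw\rangle .$$
Write $w^\sharp=-w(e)e+w_S$, with $w_S$ tangent to $S_t$. Then
$$\langle I,e\rangle=-\Pi(e,e)\,w(e)^2+\Pi(w_S,w_S),$$
which is positive definite by Assumption 2.2(ii). The claim follows from $\int_{S_t}\langle I,e\rangle=-\int_{\Gamma_t}\operatorname{div}I$. $\square$

## 6 Stability bounds for the linearized problem

Call a quantity $R(t)$ *negligible* if, for every $\delta>0$,
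$$|R(t)|\le\delta\mathcal N(t)+C_\delta\Big(\mathcal D(t)+\int_0^t\mathcal N\Big).$$
By integration in time and the trace inequality, the following are negligible:
$$\int_{M_t}(|\nabla u|^2+|u|^2),\quad \int_{\Gamma_t}(|u|^2+|\nabla z|^2+|z|^2),\quad \int_{\Sigma_t}|u|^2,\quad\int_{S_t}(|u|^2+|z|^2).$$
If $R\ge0$ is negligible, so is $(\mathcal NR)^{1/2}$. If $\mathcal N$ itself is negligible, Gronwall's lemma gives $\mathcal N\le C\mathcal D$.

A component $\phi$ of $u$ is *controlled* if $\int_{\Sigma_t}|\nabla\phi|^2+\int_{\Gamma_t}|\nabla\phi|^2$ is negligible. Every component satisfies $\Box_g\phi=O(\nabla u,u,s_1)$. By Lemma A.1, it is controlled as soon as $\|\phi\|^2_{H^1(\Gamma_t)}$ or $\|L\phi\|^2_{L^2(\Gamma_t)}$ is negligible.

**Lemma 6.1 (Energy estimate).** *Consider $(3.8)_\varepsilon$ with $z=(b,f)$.*

*(a) In (3.1), take $Y=\big(\nabla U,\nabla(A(\nu)),\nabla(A(e)),\kappa\big)$, and measure $s_3$ by the $H^1(M_t)$ norm of any $t$-flat extension. Then $\mathcal N\le C\mathcal D$, uniformly for $0\le\varepsilon\le1$.*

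*(b) For each $\varepsilon_0>0$, the strong estimate holds uniformly for $\varepsilon_0\le\varepsilon\le1$.*

*Proof.* We show that $\mathcal N$ is negligible, first in case (a).

1) By (3.8b), $U$ and $A(L)$ are controlled. So is $\zeta u$ for every smooth function $\zeta$ that vanishes on $\Gamma$.

2) Since $\operatorname{div}v=\kappa-\nu(A(\nu))+O(u)$, we have $\operatorname{div}v=O(Y,u)$. The squared $L^2(\Gamma_t)$ norms of the right sides of (3.8d) and (3.8e) are thus at most $C\mathcal N$ plus a negligible term. By (A.2), $\int_{S_t}|\nabla b|^2$ is negligible.

3) Equation (3.8c) gives
$$j=-2\Pi w+d\sigma+p,\qquad \sigma=\tfrac12\operatorname{tr}\tau,\qquad p=s_3+O(u,f).$$
Extend the boundary fields and coefficients in the last term constantly along a collar of $\Gamma$, with a cutoff. Then $\|p\|^2_{H^1(M_t)}$ and $\int_{\Gamma_t}|j|^2$ are negligible.

Now add Lemmas 5.1 and 5.2. The terms $\mp2\langle\Pi w,\Theta\rangle$ cancel. The term $\kappa j(e)$ has a negligible integral, and by step 2 so does $w(e)\Pi^{ab}\nabla_aw_b$. Up to negligible terms, we obtain
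$$c\int_{\Sigma_t}(|F|^2+\kappa^2)+c\int_{S_t}|w|^2+\int_{\Gamma_t}\big(\kappa^2+\varepsilon\langle\Theta,\Theta\rangle\big)\le\int_{\Gamma_t}\langle d\sigma+p,\Theta\rangle. \tag{6.1}$$

4) We have $\Theta=\nabla_ev-d(A(e))+O(v)$. Up to terms bounded by $C|d\sigma||v|$,
$$\langle d\sigma,\Theta\rangle=\operatorname{div}\big(\langle d\sigma,v\rangle e-e(\sigma)v^\sharp\big)+e(\sigma)\operatorname{div}v-\langle d\sigma,d(A(e))\rangle .$$
The divergence contributes at most $C\int_{S_t}|d\sigma||v|$. The other terms are bounded by $C|d\sigma|(|Y|+|u|)$. Hence $\int_{\Gamma_t}\langle d\sigma,\Theta\rangle$ is negligible.

Apart from terms without derivatives, $\int_{\Gamma_t}\langle p,\Theta\rangle$ is a finite sum of integrals $\int_{\Gamma_t}\pi\,V\phi$. Here $V$ is tangent to $\Gamma$, and $\pi,\phi$ are scalar components of $p,u$. Let $x$ be the collar coordinate, extend $V$ independently of $x$, and cut off $\pi$ inside the collar. Write the integral as $\int_{M_t}\partial_x(\pi V\phi)$, and integrate the term $\pi V\partial_x\phi$ by parts along $V$. This gives the bound
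$$C\|\pi\|_{H^1(M_t)}\big(\|\phi\|_{H^1(M_t)}+\|\nabla\phi\|_{L^2(\Sigma_t)}\big),$$
which is negligible. Thus the left side of (6.1) is negligible. Since $df=w-v$, so is $\int_{S_t}|df|^2$.

5) The relations $F(\nu,e)=j(e)+\kappa$ and $A(\nu)=A(L)-A(e)$ give
$$L(A(e))=j(e)+\kappa+e(A(L))+O(u)\quad\text{on }\Gamma .$$
By steps 1, 3 and 4, $A(e)$ is controlled. Hence $A(\nu)$ is controlled too, and $\int_{\Gamma_t}|Y|^2$ is negligible.

6) It remains to estimate $\nabla A$ on $\Sigma_t$. The formula $\nabla_eA=F(e,\cdot)+d(A(e))+O(A)$ takes care of $\nabla_eA$. Let $\alpha$ be the pullback of $A$ to $\Sigma_t$, and equip $\Sigma_t$ with the restriction $\hat g$ of $g+e^\flat\otimes e^\flat$. Projection along $e$ takes orthonormal frames of $e^\perp$ to $\hat g$-orthonormal frames. It takes $\nu$ to the $\hat g$-normal $\hat\nu$ of $S_t$. Therefore
$$d\alpha=O(F),\qquad \operatorname{div}_{\hat g}\alpha=\kappa+O\big(\nabla_eA,d(A(e)),A\big),\qquad \alpha(\hat\nu)=O(A(\nu),A(e)).$$
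Ga ffney's inequality [21, Section 5.9], with the normal trace removed by an $H^1$ extension, states that
$$\|\alpha\|_{H^1}\le C\big(\|d\alpha\|_{L^2}+\|\operatorname{div}_{\hat g}\alpha\|_{L^2}+\|\alpha\|_{L^2}+\|\alpha(\hat\nu)\|_{H^{1/2}(S_t)}\big).$$
The square of the right side is negligible. Hence so is $\int_{\Sigma_t}|\nabla A|^2$. Together with step 1, this proves (a).

For (b), repeat the argument with the norms of the strong estimate. Now $\int_{\Gamma_t}|p|^2$ is negligible, and the term $\langle p,\Theta\rangle$ in (6.1) is absorbed by $\varepsilon\langle\Theta,\Theta\rangle$. In particular $\int_{\Gamma_t}|\Theta|^2$ is negligible. Since
$$L(A(e_B))=j(e_B)+(1-\varepsilon)\Theta(e_B)+e_B(A(L))+O(u),$$
the components $A(e_B)$ are controlled as well. $\square$

**Theorem 6.2 (Linear well-posedness).** *For every $t$-flat $k$, problem (3.2) has a $t$-flat solution, given by a causal linear operator that satisfies tame estimates. Any two $t$-flat solutions differ by $\mathcal L_\xi g$, where $\xi$ is $t$-flat and vanishes on $\Gamma$.*

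*Proof.* System $(3.8)_1$ is solvable by Lemmas 4.1 and 3.2. By Lemmas 6.1(b) and A.3, so is $(3.8)_\varepsilon$ for every $\varepsilon>0$. Lemmas 6.1(a) and A.2 bound the solutions in every Sobolev space, uniformly in $\varepsilon$. A subsequence converges in $C^\infty$ to a $t$-flat solution of (3.8). The same lemmas show that this solution is unique and causal, and satisfies tame estimates.

Extend $X+f\nu$ along the collar. Lemma 3.4(a) gives a solution of (3.2). If $k=0$, Lemma 3.4(b) and uniqueness for (3.8) give $u=0$, $X=0$ and $f=0$. $\square$

## 7 Solution of the nonlinear problem

### 7.1 A chart on the space of vacuum solutions

We first parametrize vacuum metrics by gauge-dependent data, following [14]. Let $\mathring\nabla$ be the connection of $g_0$. For admissible $g$ with $g-g_0$ $t$-flat, set
$$W(g)^\mu=g^{\alpha\beta}\big(\Gamma^\mu_{\alpha\beta}(g)-\Gamma^\mu_{\alpha\beta}(g_0)\big),\qquad \mathcal R(g)=\mathcal E(g)-\tfrac12\mathcal L_{W(g)}g .$$
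Let $\mathcal B(g)$ be the restriction of $\overline{\mathring\nabla_Lg}$ to $L^\perp=\operatorname{span}(L,TS_t)$, where $L$ and the bar refer to $g$. We regard it as a tensor on $\Gamma$ by sending $e$ to $L$ and fixing $TS_t$. The map
$$\mathcal P(g)=\big(\mathcal R(g),\,W(g)|_\Gamma,\,\mathcal B(g)\big)$$
is smooth and tame, and its values are $t$-flat.

**Lemma 7.1.** *The map $\mathcal P$ has a smooth, tame, causal local inverse at every point. If $\mathcal R(g)=0$ and $W(g)|_\Gamma=0$, then $W(g)=0$ and $\mathcal E(g)=0$.*

*Proof.* We have
$$\mathcal R'(u)=-\tfrac12\Box_gu+O(\nabla u,u),\qquad \mathcal B'(u)=\nabla_L\bar u|_{L^\perp}+O(u),$$
and, for any vector $V$,
$$g(W'(u),V)=-\tfrac12(\nabla_L\bar u)(\underline L,V)-\tfrac12(\nabla_{\underline L}\bar u)(L,V)+\sum_B(\nabla_{e_B}\bar u)(e_B,V)+O(u).$$
Take first $V\in L^\perp$ and then $V=\underline L$. This shows that $\mathcal P'$ is triangular for the splitting
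$$u_1=\bar u|_{L^\perp},\qquad u_2=\bar u(\underline L,\cdot)|_{L^\perp},\qquad u_3=\bar u(\underline L,\underline L).$$
Lemmas 3.2 and B.1 give the first claim. For the second, the Bianchi identity yields $\Box_gW+\operatorname{Ric}(g)W=0$. Since $W$ is $t$-flat and vanishes on $\Gamma$, it is zero. $\square$

Suppose that $\mathcal P(g_1)=0$ and that $g_1$ satisfies Assumption 2.2 on $\Gamma$. For small $t$-flat $q$, define
$$g[q]=\mathcal P^{-1}(0,0,q),\qquad \mathcal H(q)=h(g[q])-h(g_1).$$
Each $g[q]$ is a vacuum metric, and it satisfies Assumption 2.2 because that condition is open.

**Lemma 7.2.** *The map $\mathcal H$ has a smooth, tame, causal inverse near zero.*

*Proof.* Let $g=g[q]$. The derivative of $q\mapsto g[q]$ is a bijection onto the space of $t$-flat $\dot g$ with $\mathcal E'(\dot g)=0$ and $W'(\dot g)=0$. Its inverse is $\mathcal B'$.

We have $W'(\mathcal L_\eta g)=\Box_g\eta+O(\nabla\eta,\eta)$. By Lemma 3.2, for each $t$-flat $\dot g$ there is exactly one $t$-flat $\eta$ with
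$$\eta|_\Gamma=0,\qquad W'(\dot g+\mathcal L_\eta g)=0 .$$
Adding $\mathcal L_\eta g$ changes neither $\mathcal E'(\dot g)$ nor $h'(\dot g)$. Theorem 6.2 therefore shows that $\mathcal H'(q)$ is bijective. Its inverse is a composition of causal operators satisfying tame estimates, so Lemma B.1 applies. $\square$

### 7.2 Proof of Theorem 2.3

Let $\chi_\delta(t)=\chi(t/\delta)$, where $\chi$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. If $\phi$ is $t$-flat, then $\chi_\delta\phi\to0$ in $C^\infty$ as $\delta\to0$.

**Existence.** For small $\delta$, Lemma 7.1 gives a metric $g_1$ with $\mathcal P(g_1)=(1-\chi_\delta)\mathcal P(g_0)$. Decrease $T$ so that $\mathcal P(g_1)=0$ on $M_T$ and Assumption 2.2 holds on $\Gamma_T$. The tensor $h_*-h(g_1)$ is $t$-flat. For small $\delta'$, Lemma 7.2 solves
$$\mathcal H(q)=\chi_{\delta'}\big(h_*-h(g_1)\big).$$
Then $g[q]$ solves (2.2) for $t\le\delta'$, which proves (a). Taking $g_1=g_0$ in Lemma 7.2 proves (d).

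**Continuous dependence.** Repeat the construction with each space of $t$-flat fields replaced by the space of continuous maps from the parameter space into it. These spaces are tame (Appendix B). The linear estimates are uniform in the parameter, and show that the linear solutions are continuous in it. The cutoff limits are uniform by compactness. This proves (c).

**Geometric uniqueness.** We proceed in three steps.

1) *The Taylor series agree after a change of gauge.* Extend $g$ and $\tilde g$ smoothly across $\Gamma$. In Gaussian normal coordinates based on $\Sigma_0$, the Einstein equations determine all derivatives of the metric on $\Sigma_0$ from the Cauchy data. Thus there is a diffeomorphism $\Psi_0$ into the extension, fixing $\Sigma_0$, such that $\Psi_0^*g-\tilde g$ is $t$-flat. The corner data agree, so $d\Psi_0$ is the identity on $S_0$.

Consider two embeddings $\iota$ of $\Gamma$: the inclusion and $\Psi_0|_\Gamma$. They have the same first jet on $S_0$. By (2.4), the fundamental forms that $g$ induces through either of them satisfy
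$$\beta h_*=0,\qquad G(\gamma,K,h_*)=0 \tag{7.1}$$
to infinite order on $S_0$. These are second-order equations for $\iota$.

By (3.4), the first equation contains $\partial_t^2\iota$ only through $-\gamma^{tt}h_*((\partial_t^2\iota)^\top,\cdot)$. The second contains it only through $K_{tt}$, that is, through its normal part. The dependence on $K_{tt}$ is affine, since $H^2-K_{ab}K^{ab}$ vanishes on tensors of rank one. Its slope is $2\Pi^{tt}\ne0$.

Thus (7.1) determines $\partial_t^2\iota$ on $S_0$, and its time derivatives determine all higher derivatives. The two embeddings agree to infinite order. A $t$-flat correction makes $\Psi_0$ the identity on $\Gamma$. We may therefore assume that $\tilde g-g$ is $t$-flat.

2) *Wave gauge.* Take $g_0=g_1=g$ in Section 7.1, on an interval where Assumption 2.2 holds. We seek a wave map $\Psi=\exp\xi$ from $(M,\tilde g)$ into the extension of $(M,g)$, with $\xi$ $t$-flat and zero on $\Gamma$. This is a semilinear Dirichlet problem with principal part $\Box_{\tilde g}$, and its residual at $\xi=0$ is $t$-flat. Lemmas 3.2 and B.1 and the cutoff argument solve it for a short time.

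Near $\Sigma_0$, the map $\Psi$ is a diffeomorphism of $M$ fixing $\Sigma_0$ and $\Gamma$. After replacing $\tilde g$ by $\Psi_*\tilde g$, we have $W(\tilde g)=0$ and $\mathcal R(\tilde g)=0$.

3) *Conclusion.* Set $g_\delta=g+\chi_\delta(\tilde g-g)$ and $q=\mathcal B(g_\delta)$. Then $g_\delta\to g$ and $q\to0$ as $\delta\to0$. For $t\le\delta$ we have $\mathcal P(g_\delta)=(0,0,q)$. If $\delta$ is small, causality of $\mathcal P^{-1}$ gives $g[q]=\tilde g$ for $t\le\delta$. Hence $\mathcal H(q)=0$ there. Causality of $\mathcal H^{-1}$ gives $q=0$, and then $\tilde g=g$, for $t\le\delta$. This proves (b). $\square$

## Appendix A Energy inequalities

**Lemma A.1.** *For $t$-flat functions $\phi$ on $M$ and $\psi$ on $\Gamma$,*
$$\begin{aligned}
\int_{\Sigma_t}|\nabla\phi|^2+\int_{\Gamma_t}|\nabla\phi|^2\le{}&C\int_{M_t}(|\Box_g\phi|^2+|\nabla\phi|^2)\\
&+C\min\big\{\|\phi\|_{H^1(\Gamma_t)}^2,\ \|L\phi\|_{L^2(\Gamma_t)}^2\big\},
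\end{aligned}\tag{A.1}$$
$$\int_{S_t}|d\psi|^2\le C\int_{\Gamma_t}(|\mathsf P\psi|+|d\psi|)\,|d\psi|. \tag{A.2}$$

*Proof.* Contract the stress tensor of $\phi$ with a future timelike field equal to $e\pm\frac12\nu$ on $\Gamma$. The boundary flux is
$$(\nu\phi)(e\phi)\pm\tfrac14\Big((\nu\phi)^2+(e\phi)^2-\sum_B(e_B\phi)^2\Big).$$
With the upper sign, this is at most $\frac12(L\phi)^2-c|\nabla\phi|^2$. With the lower sign, it is at most $-\frac18(\nu\phi)^2+C|d(\phi|_\Gamma)|^2$. This proves (A.1). For (A.2), apply Lemma 5.2 to $w=d\psi$, with $\gamma$ in place of $\Pi$ if $\mathsf P=\Box$. $\square$

We apply these inequalities to tensors componentwise, which adds only lower-order terms.

Let $\mathcal N_N$ and $\mathcal D_N$ be obtained from $\mathcal N$ and $\mathcal D$ by including up to $N$ further derivatives. In the terms on $\Gamma$, the additional derivatives are tangential.

**Lemma A.2.** *Suppose a triangular system or $(3.8)_\varepsilon$ satisfies the strong estimate, or that of Lemma 6.1(a), for all sources. Then the corresponding bound $\mathcal N_N\le C_N\mathcal D_N$ holds for every $N$, and the solutions satisfy tame estimates.*

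*Proof.* Choose finitely many vector fields tangent to $\Gamma$ that span $T\Gamma$ on the boundary and $TM$ elsewhere. Apply up to $N$ of them to the system. The differentiated unknowns solve the same system, with the differentiated sources plus commutators. The orders of the commutators are bounded as follows.

| Source | Order in $u$ | Order in $z$ | Norm |
|---|---|---|---|
| $s_1$ | $N+1$ | absent | $L^2(M_t)$ |
| $s_2$ | $N-1$ | $N-1$ | $H^1(\Gamma_t)$ |
| $s_3$ | $N$ | $N$ | $L^2(\Gamma_t)$ or $H^1(M_t)$ |
| $s_4$ | $N$ | $N+1$ | $L^2(\Gamma_t)$ |

We extend boundary fields along the collar where needed. By the trace inequality, each squared norm is at most
$$C\big(\|u\|^2_{H^{N+1}(M_t)}+\|z\|^2_{H^{N+1}(\Gamma_t)}\big)\le C\int_0^t\mathcal N_N .$$
Since $\Gamma$ is noncharacteristic, the wave equation expresses the higher normal derivatives of $u$ through those already estimated. Gronwall's lemma gives the bound.

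The constant in the basic estimate depends only on a fixed $C^r$ norm of $g$. Interpolation bounds each product in the commutators by its two extreme terms. The first is the one just treated. The square of the second is at most $C_N\|g\|^2_{C^{N+r}}\mathcal D_0$, after increasing $r$ independently of $N$. The interpolation constants are uniform in $t$, since the unknowns extend by zero to negative times. Sobolev embedding gives the tame estimates. $\square$

**Lemma A.3.** *Let $\mathsf S_\rho$, $0\le\rho\le1$, be an affine family of such systems, with the same second-order terms and the same Dirichlet components. Suppose the strong estimate holds uniformly in $\rho$. If $\mathsf S_0$ is solvable for all sources, so is $\mathsf S_1$.*

*Proof.* Fix $N\ge2$. Complete the sources in the norm $\mathcal D_N(T)^{1/2}$, and the unknowns $y$ in the norm $\|\mathsf S_0y\|$. Then $\mathsf S_0$ is an isomorphism. The norm of $(\mathsf S_\rho-\mathsf S_0)y$ is bounded by $C\sup_t\mathcal N_N^{1/2}$. Lemma A.2, applied to both systems, shows that $\|\mathsf S_\rho y\|$ and $\|\mathsf S_0y\|$ are uniformly equivalent.

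By the method of continuity, $\mathsf S_1$ is an isomorphism. The solutions for different $N$ coincide by uniqueness. They are therefore smooth and $t$-flat. $\square$

*Proof of Lemma 3.2.* Use the terminology of Section 6, with $Y=\nabla u$. By (A.1), the components $u_0,u_1,\dots,u_I$ are controlled in this order, and so is the part of $u$ away from $\Gamma$. By (A.2), $\int_{S_t}|\nabla z|^2$ is negligible. This proves the strong estimate, and hence uniqueness and causality. Lemma A.2 gives the tame estimates.

For existence, multiply all $O$-terms by $\rho$. At $\rho=0$ we have a Cauchy problem on $\Gamma$ and, in adapted frames, scalar Dirichlet and Sommerfeld problems coupled only through lower-order terms. Their solvability for $t$-flat sources is classical [5, 13, 14, 19]. Lemma A.3 completes the proof. $\square$

## Appendix B The inverse function theorem

Spaces of $t$-flat fields on $M$ or $\Gamma$ are tame Fréchet spaces in the sense of Hamilton [12, Section II.1.3]. Indeed, Seeley extension across the other faces makes them tame direct summands of spaces of fields vanishing to infinite order on the whole boundary of a compact manifold.

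A tame space is a tame direct summand of a space of exponentially decreasing sequences in a Banach space $B$. Replacing $B$ by $C(\mathcal K;B)$ shows that continuous maps from a compact space $\mathcal K$ into a tame space again form a tame space.

**Lemma B.1 (Nash–Moser).** *Let $\Phi$ be a smooth tame map between open subsets of these spaces. Suppose that $\Phi'(y)$ is bijective for every $y$, and that its inverse is causal and satisfies tame estimates. Then $\Phi$ has a smooth, tame, causal local inverse at every point.*

*Proof.* The estimates and the formula for a difference of inverses show that $(y,k)\mapsto\Phi'(y)^{-1}k$ is continuous and tame. It is then smooth and tame by [12, Theorem II.3.1.1]. The Nash–Moser theorem [12, Theorem III.1.1.1] gives a smooth tame local inverse. Restrict it to a convex neighborhood. Integrating its derivative along line segments shows that it is causal. $\square$
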